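# Gonality of abstract modular curves in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric gonality conjecture of Cadoret and Tamagawa. The covers of a curve attached to the mod-$\ell$ cohomology of a smooth proper family have gonality at least a power of $\ell$, unless they are dominated by one fixed cover. This follows from a theorem on primitive covers of curves. Its constants depend neither on the base curve nor on the characteristic, and it allows wild ramification.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p\ge0$. Curves are smooth and connected unless given as subvarieties of affine space. The gonality $\operatorname{gon}(X)$ is the least degree of a nonconstant function in $k(X)$. Given a finite quotient $\pi_1(X)\to\Gamma$ and a subgroup $U\le\Gamma$, write $X_U\to X$ for the corresponding cover.

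For a smooth proper family $\mathcal X\to X$ and a prime $\ell\ne p$, let $\Gamma_\ell$ be the image of $\pi_1(X)$ acting on $H_\ell=H^i(\mathcal X_{\bar\eta},\mathbb F_\ell)$. The covers $X_U$ with $U\le\Gamma_\ell$ are called *abstract modular curves*. They include the analogues of $Y_0(\ell)$ and $Y_1(\ell)$. Cadoret and Tamagawa [CT16] conjectured that, under a necessary condition, the geometric gonality of these analogues tends to infinity with $\ell$.

### Known results

* In characteristic $0$, Ellenberg, Hall and Kowalski [EHK] proved gonality growth. Over a fixed base, their bound is linear in the degree of the cover up to logarithms. The proof uses expansion in Cayley graphs and the Li–Yau inequality, and is analytic.
* In characteristic $p$, Poonen [Po] proved gonality growth for classical modular curves with $p$ fixed. Cadoret [Ca] proved it for the Galois covers analogous to $Y(\ell)$.
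* For general $X_U$ in characteristic $p$, Cadoret and Tamagawa proved that the *genus* tends to infinity [CT19a]. In [CT16] they proved growth of the *arithmetic* gonality, over a finitely generated field, for the analogue of $Y_1(\ell)$. They obtained partial results on geometric gonality.

To my knowledge the geometric conjecture has remained open for $p>0$.

### New results

A *section* of a group is a quotient of a subgroup. For $p>0$ and an integer $J\ge1$, call a finite group **$J$-admissible** if

1. every section whose commutator subgroup is a $p$-group has an abelian normal subgroup of index at most $J$;
2. every elementary abelian $p$-section has order at most $p^J$.

For $p=0$, every finite group is declared $J$-admissible. Admissibility passes to sections.

**Theorem A.** *For integers $b,J\ge1$ there are $c>0$, $n_0$ and $J'$, depending only on $b$ and $J$, with the following property. Let $Y\to X$ be a separable cover of curves over $k$ of degree $n\ge n_0$. Suppose its monodromy group $G$ is primitive, $J$-admissible and of order at most $n^b$.*

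*If $f\in k(Y)$ is nonconstant of degree at most $n^c$, then its conjugates over $k(X)$ generate over $k$ a function field of genus at most $1$, on which $G$ acts faithfully. In particular, $G$ has an abelian normal subgroup of index at most $J'$.*

For $\Gamma\le \mathrm{GL}_h(\mathbb F_\ell)$, let $\Gamma^+$ be the subgroup generated by the elements of order $\ell$.

**Theorem B.** *For each $h$ there are $c(h)>0$ and $\ell_0(h)$ with the following property. Let $X$ be any curve over $k$, and let $\ell\ge\ell_0(h)$ be a prime different from $p$. Let $\Gamma\le\mathrm{GL}_h(\mathbb F_\ell)$ be a quotient of $\pi_1(X)$ with $\Gamma^+$ perfect. Then*
$$\operatorname{gon}(X_U)>\ell^{c(h)}\qquad\text{for every }U\le\Gamma\text{ not containing }\Gamma^+ .$$

**Corollary C (the geometric gonality conjecture).** *Let $\mathcal X\to X$ be smooth and proper. There are a finite connected étale cover $X'\to X$ and $c>0$ such that, for all large $\ell$ and all $U\le\Gamma_\ell$, either $X'\to X$ factors through $X_U$, or $\operatorname{gon}(X_U)>\ell^c$.*

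*In particular, the least gonality of $X_U$, for $U$ the stabilizer of a nonzero vector or of a line, tends to infinity if and only if $H_\ell^{\pi_1(X')}=0$ for all large $\ell$.*

The first alternative gives $\operatorname{gon}(X_U)\le\operatorname{gon}(X')$. So this evident obstruction to gonality growth is the only one. Our exponent is small, and in characteristic $0$ over a fixed base the bound of [EHK] is stronger.

### Method

Anni, Assaf and Lorenzo García [AAL] rule out smooth plane models of modular curves by playing the genus–degree formula against a lower bound that is linear in the index. They also use automorphisms and Riemann–Hurwitz. Our proof involves an analogous conflict, but with the gonality bound as output rather than input.

The conjugates of a function of small degree place the Galois closure on a $G$-invariant variety with equations of controlled degree (§5). On a suitable curve in that variety, a genus–degree inequality (§3) contradicts the Hurwitz bound (§2), which is linear in the group order, unless the genus is at most $1$. A version of the joints argument from incidence geometry (§4) then shows that the variety is itself a curve.

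## 2. Admissible groups

We use the theorem of Larsen and Pink [LP, Theorem 0.2]. Let $\Gamma$ be a finite subgroup of $\mathrm{GL}_s$ over a field of characteristic $q>0$. Then it has normal subgroups $\Gamma_3\le\Gamma_2\le\Gamma_1$ such that:

* $[\Gamma:\Gamma_1]$ is bounded in terms of $s$ alone;
* $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $q$;
* $\Gamma_2/\Gamma_3$ is abelian of order prime to $q$;
* $\Gamma_3$ is a $q$-group.

**Lemma 1.** *(a) If $\ell\ne p$, then $\mathrm{GL}_h(\mathbb F_\ell)$ is $J$-admissible with $J$ depending only on $h$.*

*(b) A $J$-admissible subgroup $N$ of $\mathrm{GL}_s$ over a field of characteristic $p$ has an abelian normal subgroup of index bounded in terms of $J$ and $s$.*

*Proof.* For $p=0$, (a) is vacuous and (b) is Jordan's theorem. Let $p>0$.

(a) Let $I$ be a quotient of a subgroup $\Gamma$, with $[I,I]$ a $p$-group. Let $I_i$ be the image of $\Gamma_i$. Since $I$ is solvable, $I_1=I_2$. The group $[I_2,I_2]$ is both an $\ell$-group and a $p$-group, so it is trivial. This proves condition 1.

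In particular, every $p$-subgroup has an abelian subgroup of bounded index. That subgroup is diagonalizable over $\bar{\mathbb F}_\ell$, so it is generated by $h$ elements. Thus $p$-subgroups have boundedly many generators, which gives condition 2.

(b) Apply Larsen–Pink to $N$. By condition 1, $N_2$ has an abelian subgroup of index at most $J$. It remains to bound $|N_1/N_2|$.

Condition 2 bounds the number of simple factors and their Lie ranks. In a Borel subgroup $U\rtimes T$ of a factor, $T$ acts faithfully on $U$, so every abelian normal subgroup lies in $U$. Condition 1 gives $|T|\le J$, which bounds the size of the defining field. ∎

Since $\mathrm{PGL}_2\subset \mathrm{GL}_4$, part (b) applies to groups acting faithfully on $\mathbb P^1$. On a curve of genus $1$, the translations have index at most $24$ in the automorphism group.

**Lemma 2 (Hurwitz bound).** *Suppose a $J$-admissible group $A$ acts faithfully on a projective curve of genus $g\ge2$ over an algebraically closed field of characteristic $p$. Then $|A|\le C(J)(g-1)$.*

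*Proof.* Assume $p>0$, the other case being classical. Let $g_0$ be the genus of the quotient. In terms of the upper ramification filtrations at the branch points $x$, Riemann–Hurwitz reads
$$\frac{2g-2}{|A|}=2g_0-2+\sum_x\int_{-1}^\infty\Big(1-\frac1{|I_x^v|}\Big)\,dv .$$

By condition 1, the irreducible complex characters of an inertia group $I$ have degree at most $J$. If $v$ is a jump, choose an irreducible character $\chi$ of $I/I^{v+}$ that is nontrivial on $I^v$. Its Artin conductor is $\chi(1)(v+1)$, and this is an integer [Se, VI §2]. So all jumps lie in $\frac1{J!}\mathbb Z$, and
$$J!\,\frac{2g-2}{|A|}=a+\sum_i\Big(1-\frac1{n_i}\Big)$$
with integers $a\ge-2\cdot J!$ and $n_i\ge2$.

Numbers of this form admit no infinite strictly decreasing sequence. Indeed, along such a sequence $a$ and the number of terms are bounded. On a subsequence they are constant and each $n_i$ is nondecreasing, which is absurd. Hence there is a least positive number of this form, and it depends only on $J$. ∎

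## 3. A genus–degree inequality

In this section $K$ is any algebraically closed field. For a closed subset $Z\subset\mathbb A^t_K$, let $h_Z(M)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $M$. Let $V\subset \mathbb A^t_K$ be the zero set of some polynomials of degree at most $m$, where $m\ge1$.

The estimates below are essentially those of Chardin and Philippon [Ch, CP]. We prove the lower bound to make clear that the equations need not define a reduced scheme.

**Lemma 3.** *Any finite set $\Sigma$ of isolated points of $V$ imposes independent conditions on polynomials of degree at most $tm$.*

*Proof.* This is the classical Bezoutian argument. Take $t$ general linear combinations $P_1,\dots,P_t$ of the equations. The points of $\Sigma$ remain isolated in their zero set. Let $R$ be the product of the local rings of $K[x]/(P_1,\dots,P_t)$ at these points. Write
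$$P_i(x)-P_i(y)=\sum_j a_{ij}(x,y)(x_j-y_j),\qquad \deg a_{ij}<m,$$
and put $\Delta=\det(a_{ij})$. By Cramer's rule, $(x_j-y_j)\Delta=0$ in $R\otimes_K R$. Hence the map
$$\operatorname{Hom}_K(R,K)\to R,\qquad\lambda\mapsto(1\otimes\lambda)\Delta$$
is $R$-linear.

The simple submodules of the source are spanned by the evaluations at points $\gamma\in\Sigma$. Evaluation at $\gamma$ maps to $\Delta(x,\gamma)$. This is the transition determinant between the regular sequences $(P_i)$ and $(x_j-\gamma_j)$. It therefore generates the socle of the local ring at $\gamma$ [BH, §2.3], and is nonzero.

So the map is injective, and hence bijective. Its image is spanned by polynomials of degree at most $tm$, and $R$ surjects onto $K^\Sigma$. ∎

**Lemma 4.** *Let $Z$ be a union of $r$-dimensional irreducible components of $V$, with $r\ge1$. For $M\ge tm$,*
$$\deg Z\binom{M-tm+r}{r}\le h_Z(M)\le\deg Z\binom{M+r}{r}.$$
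*If $Z$ is an irreducible curve, its geometric genus is at most $tm\deg Z$.*

*Proof.* The upper bound holds for every reduced equidimensional variety [Ch].

For the lower bound, choose general affine-linear forms $u_1,\dots,u_r$. Their zero set meets $Z$ transversally in $\deg Z$ smooth points $\gamma_i$, which lie on no other component of $V$. Lemma 3, applied to $V\cap\{u=0\}$, gives polynomials $Q_i$ of degree at most $tm$ with $Q_i(\gamma_j)=\delta_{ij}$.

The products $Q_iu^\alpha$ are linearly independent on $Z$. To see this, suppose $\sum Q_iF_i(u)=0$ is a nontrivial relation, and choose $i$ for which $F_i$ has least order at $0$. At $\gamma_i$ the $u$'s are local coordinates, and the lowest homogeneous part of the sum is that of $F_i$. This is a contradiction. Counting the products of degree at most $M$ proves the lower bound.

If $Z$ is an irreducible curve of geometric genus $g$, Riemann–Roch on its normalization gives $h_Z(M)\le M\deg Z+1-g$ for large $M$. Comparing with the lower bound gives $g\le tm\deg Z$. ∎

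## 4. A joints lemma

The next proof adapts the polynomial method for the joints problem, due to Guth–Katz [GK] and simplified by Kaplan–Sharir–Shustin and by Quilodrán. The degree of a rational function on a one-dimensional algebraic group is its number of poles on the smooth completion.

**Lemma 5.** *Let $K$ be algebraically closed. Let a finite group $N$ act on a field $F\supset K$ over $K$, and on a finite set $\Omega$. Let $x_\omega\in F$ satisfy $\sigma x_\omega=x_{\sigma\omega}$. Let $\mathbb G$ be a connected one-dimensional algebraic group over $K$, with a nonzero tangent vector $\partial$ at the identity. Let $A\le N$ be a subgroup with an embedding in $\mathbb G(K)$.*

*Suppose there are functions $\varphi_\omega\in F(\mathbb G)$ of degree at most $\delta$, regular on $A$, with*
$$\varphi_\omega(a)=a x_\omega\qquad(a\in A).$$
*Put $\xi=(\partial\varphi_\omega)_\omega\in F^\Omega$, and let $N$ act on $F^\Omega$ by $(\sigma v)_\omega=\sigma(v_{\sigma^{-1}\omega})$. If $s$ is a positive integer with*
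$$s^2\delta|N|^{1/s}<|A|,$$
*then the $K$-span of $N\xi$ has dimension less than $s$.*

*Proof.* Suppose that $v_i=\sigma_i\xi$, for $1\le i\le s$, are linearly independent. Let $L$ be the fraction field of the domain $F^{\otimes_K s}$, with the diagonal action of $N$. Let $\iota_1,\dots,\iota_s:F\to L$ be the natural equivariant embeddings.

The alternating tensor of $v_1,\dots,v_s$ is nonzero. Choosing a nonzero coordinate of it, we obtain $\omega_1,\dots,\omega_s$ with
$$\det\big(\iota_j(v_{i,\omega_j})\big)_{i,j}\ne0. \tag{1}$$

Put $y_j=\iota_j(x_{\omega_j})$ and $y=(y_1,\dots,y_s)$. Let $P$ be a nonzero polynomial over $\bar L$ of least degree vanishing on the orbit $Ny$. Counting monomials gives $\deg P\le s|N|^{1/s}$.

Fix $g\in N$ and $i$. Let $\psi_j\in L(\mathbb G)$ be obtained by applying $g\iota_j\sigma_i$ to the coefficients of $\varphi_{\sigma_i^{-1}\omega_j}$. Then
$$\psi_j(a)=g\sigma_ia\sigma_i^{-1}(y_j)\quad(a\in A),\qquad \partial\psi_j=g\iota_j(v_{i,\omega_j}).$$
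The function $P(\psi_1,\dots,\psi_s)$ vanishes on $A$ and has degree at most $s\delta\deg P<|A|$. So it is zero. Applying $\partial$ gives
$$\sum_j(\partial_jP)(gy)\cdot g\iota_j(v_{i,\omega_j})=0 .$$

This holds for all $i$ and $g$. By (1), every partial derivative of $P$ vanishes on $Ny$, and is therefore zero by minimality. So $P$ is constant or, in positive characteristic, a $p$-th power. Both contradict the choice of $P$. ∎

## 5. An invariant variety through the Galois closure

Assume the hypotheses of Theorem A, with
$$\kappa=4b+1,\qquad \varepsilon_i=\frac{1}{4J(2\kappa)^i}\quad(0\le i\le\kappa),\qquad c=\varepsilon_\kappa .$$
Throughout §§5–6, $n$ is large in terms of $b,J$. All implied constants and $o(1)$ terms depend only on $b,J$.

Let $C$ be the Galois closure of $Y\to X$. Write $Y=C/H$ and $\Omega=G/H$. Since $\deg f<n$, we have $f\notin k(X)$. As $H$ is maximal, it is the stabilizer of $f$. So the conjugates $f_\omega$, for $\omega\in\Omega$, are distinct. On $C$ they have a common degree
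$$D\le n^{c-1}|G|\le n^b .$$

For $T\subset\Omega$, define:

* $C_T\subset\mathbb A^T$, the closure of the image of $(f_\omega)_{\omega\in T}$;
* $V(T,m)$, the zero set of all polynomials of degree at most $m$ vanishing on $C_T$;
* $\rho(T,m)$, the largest dimension of a component of $V(T,m)$ containing $C_T$.

Counting poles gives
$$h_{C_T}(M)\le |T|MD+1. \tag{2}$$

### Step 1. A bounded set of coordinates controls the others

Let $\mu=\lfloor n^{1/4}\rfloor$. Call $S\subset\Omega$ *free* if the monomials in $(f_\omega)_{\omega\in S}$ with all exponents at most $\mu$ are linearly independent over $k$. For a free set, counting poles gives $(\mu+1)^{|S|}\le|S|\mu D+1$. This fails for $|S|=4b+2$. Subsets of free sets are free, so every free set has at most $\kappa$ elements.

Fix a maximal free set $S$. For each $\omega\notin S$ there is a nonzero polynomial relation between $f_\omega$ and $(f_\tau)_{\tau\in S}$ with all exponents at most $\mu$. Its total degree is at most $n^{1/2}$. View it as a polynomial in the $\omega$-coordinate. By freeness, its nonzero coefficients do not vanish identically on $C_S$. Applying elements of $G$ to these relations, we obtain:

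> $(*)$ Let $\sigma\in G$, $T\supset\sigma S$ and $m\ge n^{1/2}$. If $W$ is irreducible and $C_T\subset W\subset V(T,m)$, then $k(W)$ is algebraic over the field generated by the coordinates indexed by $\sigma S$.

For $T\subset T'$, the coordinate projection sends $V(T',m)$ into $V(T,m)$. So by $(*)$, for $T\supset S$ and $m\ge n^{1/2}$, the number $\rho(T,m)$ lies in $[1,\kappa]$ and is nonincreasing in both $T$ and $m$.

### Step 2. A range in which the dimension is constant

Put $\Lambda=\lceil(\log n)^2\rceil$ and $m_i=\lceil n^{1-\varepsilon_i}\rceil$. Let
$$\rho_i=\min\{\rho(T,m_i): T\supset S,\ |T|\le4^i\Lambda\}.$$
Then $\kappa\ge\rho_0\ge\dots\ge\rho_\kappa\ge1$. Choose $i<\kappa$ with $\rho_i=\rho_{i+1}$, and choose $T_0$ attaining $\rho_i$. Write
$$r=\rho_i,\quad\varepsilon=\varepsilon_i,\quad m=m_i,\quad M=m_{i+1},\quad t=4^\kappa\Lambda .$$
Then $t=n^{o(1)}$ and $tm/M\to0$.

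Call $T$ *allowed* if $T\supset T_0$ and $|T|\le4^{i+1}\Lambda$. By monotonicity,
$$\rho(T,m)=\rho(T,M)=r\qquad\text{for every allowed }T. \tag{3}$$

### Step 3. Uniqueness and degree

Let $T$ be allowed. By (3), there is an irreducible $r$-dimensional $Z$ with $C_T\subset Z\subset V(T,M)$, and any such $Z$ is a component of $V(T,m)$.

Suppose $Z\neq Z'$ are two such varieties, with $\deg Z\le\deg Z'$. Every closed set between $C_T$ and $V(T,M)$ has the same Hilbert function at $M$. So $h_{Z\cup Z'}(M)=h_Z(M)$, and Lemma 4 gives
$$2\binom{M-tm+r}{r}\le\binom{M+r}{r}.$$
This is false because $tm/M\to0$.

Thus $Z$ is unique. Call it $Z_T$. By Lemma 4 and (2),
$$\deg Z_T\le e:=2^{r+1}r!\,\frac{tD}{M^{r-1}}. \tag{4}$$
If $T\subset T'$ are allowed, then $(*)$ and uniqueness show that the projection $Z_{T'}\to Z_T$ is dominant and generically finite. By Bézout, its degree is at most $e$.

### Step 4. The action of $G$

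Starting from $T_0$, add one index at a time, as long as some index enlarges the field $k(Z_T)$. Each addition at least doubles the degree over $k(Z_{T_0})$. So there are at most $\log_2e=O(\log n)$ additions, and all sets involved are allowed.

We reach a set $T_1$ with $|T_1|\le2\cdot4^i\Lambda-2$ such that
$$E:=k(Z_{T_1})=k(Z_{T_1\cup\{\omega\}})\qquad\text{for all }\omega\in\Omega.$$
Each coordinate therefore defines an element $x_\omega\in E$. By compatibility of the projections, $(x_\omega)_{\omega\in T}$ is a generic point of $Z_T$ for every allowed $T\supset T_1$. The $x_\omega$ are distinct, because $C_T\subset Z_T$ and the $f_\omega$ are distinct.

Fix $\sigma\in G$ and $\omega\in\Omega$, and put $T=T_1\cup\{\omega\}$. The set $T'=T\cup\sigma T$ is allowed. Consider the projection
$$\mathbb A^{T'}\to\mathbb A^T,\qquad z\mapsto(z_{\sigma\tau})_{\tau\in T}.$$
It maps $C_{T'}$ dominantly to $C_T$, so it maps $V(T',M)$ into $V(T,M)$. By $(*)$ for $\sigma S$, the image of $Z_{T'}$ has dimension $r$. By uniqueness, its closure is $Z_T$.

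Hence $x_\tau\mapsto x_{\sigma\tau}$, for $\tau\in T$, defines a $k$-embedding $E\to E$. It is determined by its values on the indices in $T_1$, so it does not depend on $\omega$. We have proved:

> $G$ acts faithfully on the field $E$, of transcendence degree $r$ over $k$, with $\sigma x_\omega=x_{\sigma\omega}$.

## 6. Proof of Theorem A

### Step 5. A fibration in curves of genus at most one

As $k$ is perfect, there are $\omega_1,\dots,\omega_r\in T_1$ such that $x_{\omega_1},\dots,x_{\omega_r}$ is a separating transcendence basis of $E/k$. Let $B_0=k(x_{\omega_1},\dots,x_{\omega_{r-1}})$, and let $B$ be its algebraic closure in $E$. Put
$$\beta=[B:B_0],\qquad e'=e/\beta .$$
Then $B/B_0$ is separable and $E/B$ is regular. All algebraic closures below are taken inside a fixed $\bar E$. Let $\Phi$ be the smooth projective curve over $\bar B$ with function field $E\bar B=E\otimes_B\bar B$.

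For allowed $T\supset T_1$, project $Z_T$ to $\mathbb A^{r-1}$ by the coordinates $\omega_1,\dots,\omega_{r-1}$. The geometric generic fibre has $\beta$ conjugate components, one of which has smooth model $\Phi$. By Bézout and (4), each has degree at most $e'$. In particular $e'\ge1$. Taking $T=T_1\cup\{\omega\}$, we get
$$\deg_\Phi x_\omega\le e'\qquad(\omega\in\Omega). \tag{5}$$

Since $Z_{T_1}$ is a component of $V(T_1,m)$, the components of its geometric generic fibre are components of a linear section of $V(T_1,m)_{\bar B}$. Lemma 4 gives
$$g(\Phi)\le tme'=e'\,n^{1-\varepsilon+o(1)}. \tag{6}$$

The pointwise stabilizer of $\omega_1,\dots,\omega_{r-1}$ has order at least $|G|/n^{r-1}$, and it acts on $B$ over $B_0$. The kernel $A_1$ of this action has index at most $\beta$ and acts faithfully on $\Phi$. Using (4), $r\le\kappa$ and $c\le\varepsilon_{i+1}=\varepsilon/(2\kappa)$, we get
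$$\frac{|A_1|}{e'}\ \ge\ \frac{|G|}{n^{r-1}e}\ \ge\ n^{1-c-o(1)}\Big(\frac Mn\Big)^{r-1}\ \ge\ n^{1-\varepsilon/2-o(1)}. \tag{7}$$
If $g(\Phi)\ge2$, then (6) and (7) contradict Lemma 2. So $g(\Phi)\le1$.

If $r=1$, then $Z_T=C_T$, $B=k$, and $E=k(f_\omega:\omega\in\Omega)$. This gives Theorem A, with the last assertion following from the remarks after Lemma 1.

**From now on assume $r\ge2$.** We derive a contradiction. Note that $x_{\omega_1}$ is constant on $\Phi$, while $x_{\omega_r}$ is a separating function on $\Phi$.

### Step 6. Interpolation on a one-dimensional group

Let $E'$ and $B'$ be the perfect closures of $E$ and $B$. The action of $G$ extends uniquely to $E'$. Put
$$K=\bigcap_{\sigma\in G}\sigma B' .$$
This field is perfect, $G$-stable and algebraically closed in $E'$. Let $N\trianglelefteq G$ be the kernel of the action on $K$. Then $A_1\le N$, and $N$ acts over $\bar K$ on the perfect field $F=E'\bar K=E'\otimes_K\bar K$.

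**Claim.** *There are a connected one-dimensional group $\mathbb G/\bar K$, a subgroup $A\le A_1$ embedded in $\mathbb G(\bar K)$, a number $\delta\ge1$, and functions $\varphi_\omega\in F(\mathbb G)$ of degree at most $\delta$, regular on $A$, such that*
$$\varphi_\omega(a)=ax_\omega\ \ (a\in A),\qquad |A|\ge\delta\, n^{1/(2J)},\qquad\partial\varphi_{\omega_1}=0,\qquad\partial\varphi_{\omega_r}\ne0 .$$

It suffices to find such functions in $\bar E(\mathbb G)$. Indeed, each then agrees with its $\operatorname{Gal}(\bar E/F)$-conjugates at $|A|>2\delta$ points, so it lies in $F(\mathbb G)$.

A finite abelian subgroup of $\mathrm{PGL}_2(\bar B)$ of order greater than $4$ is conjugate into $\mathbb G_m$ or $\mathbb G_a$. By Lemma 1 and the remarks after it, $A_1$ has a subgroup $A_2$ of bounded index of one of the following three kinds. Inequality (7) also holds for $A_2$.

**(i) $\Phi=\mathbb P^1$ with coordinate $y$, and $A_2$ acts by scalings.** Take $\mathbb G=\mathbb G_m$, $A=A_2$ and $\delta=e'$. The elements of $A$ are roots of unity, so they lie in $\bar K$. Regard $x_\omega$ as a rational function of $y$ and set $\varphi_\omega(u)=x_\omega(uy)$. The claim follows from (5), (7) and the remark ending Step 5.

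**(ii) $\Phi$ has genus $1$, and $A_2$ acts by translations.** The curve $\Phi$ is defined over $B'$, with function field $EB'$. Let $\mathcal E/B'$ be its Jacobian, so that $A_2\subset\mathcal E(B')$. We first show that $j(\mathcal E)\in K$.

Otherwise, $j(\mathcal E)$ is transcendental over $\sigma B'$ for some $\sigma$. The field $E\cdot\overline{\sigma B}$ is a function field of genus $1$ over $\overline{\sigma B}$. The curve $\mathcal E$ and the points of $A_2$ are defined over a finite purely inseparable extension of this field. That extension still has genus $1$, and $j(\mathcal E)$ is nonconstant in it.

The group $A_2$ contains a point of order $\nu\ge|A_2|^{1/4}$, with $\nu$ either invertible in $k$ or a power of $p$. So a curve of genus $1$ dominates $X_1(\nu)$ or the Igusa curve of level $\nu$. By their genus formulas [KM, Chapters 10 and 12], these have genus at least $2$ once $\nu$ exceeds an absolute constant. This contradiction proves $j(\mathcal E)\in K$.

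Thus $\mathcal E_{\bar B}\cong\mathbb G_{\bar B}$ for an elliptic curve $\mathbb G/\bar K$. The torsion group $A=A_2$ lies in $\mathbb G(\bar K)$. Let $z\in\Phi(\bar E)$ be the tautological generic point. Set $\varphi_\omega(u)=x_\omega(z+u)$ and $\delta=e'$. The claim follows as in (i), since a separating function is unramified at $z$.

**(iii) $p>0$, $\Phi=\mathbb P^1$, and $A_2\subset(\bar B,+)$ acts by $y\mapsto y+a$.** Admissibility and (7) give $p^J\ge|A_2|\ge n^{3/4}$.

Let $Q_\omega$ be the stabilizer of $\omega$ in $A_2$, so that $|Q_\omega|\ge|A_2|/n$. The polynomial $\theta_\omega(y)=\prod_{q\in Q_\omega}(y-q)$ is additive and generates the $Q_\omega$-invariant functions on $\Phi$. Hence $x_\omega=R_\omega(\theta_\omega(y))$ for a rational function $R_\omega$ over $\bar B$. By (5) and (7),
$$\deg R_\omega\le \frac{e'n}{|A_2|}\le n^{\varepsilon/2+o(1)}\le\delta:=n^{1/(4J)} .$$

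As $x_{\omega_r}$ is nonconstant, $|Q_{\omega_r}|\le e'<|A_2|$. Choose $a_0\in A_2\setminus Q_{\omega_r}$. Take $\mathbb G=\mathbb G_a$, and identify $A=\mathbb F_p\,a_0$ with $\mathbb F_p\subset\mathbb G_a(\bar K)$. Set
$$\varphi_\omega(u)=R_\omega\big(\theta_\omega(y)+u\,\theta_\omega(a_0)\big).$$
For $u\in\mathbb F_p$, additivity gives $\varphi_\omega(u)=x_\omega(y+ua_0)$, as required. Also $|A|=p\ge n^{3/(4J)}=\delta n^{1/(2J)}$.

Finally, $\varphi_\omega'(0)=R_\omega'(\theta_\omega(y))\,\theta_\omega(a_0)$. This is zero for $\omega_1$. It is nonzero for $\omega_r$, because $x_{\omega_r}$ is separating and $a_0\notin Q_{\omega_r}$. The claim is proved.

### Step 7. The contradiction

Apply Lemma 5 over $\bar K$ with $s=4bJ$. Its hypothesis holds because $|N|^{1/s}\le n^{1/(4J)}$. So $\xi=(\partial\varphi_\omega)_\omega$ generates a representation of $N$ over $\bar K$ of dimension less than $s$.

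By Lemma 1(b), the image of $N$ in this representation has an abelian normal subgroup of index dividing an integer $q=q(b,J)$. Let $N_0$ be generated by the $q$-th powers in $N$. Then $N_0$ and $[N_0,N_0]$ are normal in $G$, and $[N_0,N_0]$ fixes $\xi$.

Since $\xi_{\omega_1}=0$ and $\xi_{\omega_r}\neq0$, the group $[N_0,N_0]$ is not transitive on $\Omega$. By primitivity it is trivial. So $N_0$ is an abelian normal subgroup of a primitive group, and it meets every point stabilizer trivially.

As $A$ fixes $\omega_1$, it follows that $a^q=1$ for every $a\in A$. In all three cases $A$ is abelian with at most two generators. Therefore $|A|\le q^2$, which contradicts $|A|\ge n^{1/(2J)}$.

Thus $r=1$, and Theorem A is proved. ∎

## 7. Proofs of Theorem B and Corollary C

We use the standard fact that if one curve dominates another, its gonality is at least as large [Po].

*Proof of Theorem B.* Put $\Delta=U\Gamma^+$. Since $U\ne\Delta$, we may choose a maximal subgroup $U'$ of $\Delta$ containing $U$. It does not contain $\Gamma^+$.

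The cover $X_{U'}\to X_\Delta$ has primitive monodromy group $G$, a quotient of $\Delta$. Let $n$ be its degree. The image $G^+$ of $\Gamma^+$ in $G$ is nontrivial, perfect, and generated by elements of order $\ell$. Hence $n\ge\ell$ and $|G|\le\ell^{h^2}\le n^{h^2}$. By Lemma 1(a), $G$ is $J$-admissible with $J$ depending only on $h$.

Every normal subgroup of $G$ of index less than $\ell$ contains $G^+$, so it is not abelian. Apply Theorem A with $b=h^2$. For $\ell>\max(n_0,J')$ it gives
$$\operatorname{gon}(X_U)\ge\operatorname{gon}(X_{U'})>n^c\ge\ell^c. \qquad ∎$$

*Proof of Corollary C.* We use two published facts.

* The dimension of $H_\ell$ is constant for large $\ell$ (Gabber, Orgogozo; see [CHT, Fact 3.1]).
* There is a connected Galois étale cover $X'\to X$ such that, for large $\ell$, the image of $\pi_1(X')$ in $\mathrm{GL}(H_\ell)$ is perfect and generated by elements of order $\ell$ (Cadoret–Tamagawa [CT19a, CT19b]; see [CHT, Fact 3.4]).

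When moreover $\ell>\deg(X'/X)$, this image equals $\Gamma_\ell^+$. If $U\supset\Gamma_\ell^+$, then $X'\to X$ factors through $X_U$. Otherwise Theorem B applies.

For the last assertion, note that $\Gamma_\ell^+$ has no nontrivial homomorphism to $\mathbb F_\ell^\times$. So it stabilizes a line only if it fixes that line pointwise. Hence the stabilizer of some nonzero vector, or of some line, contains $\Gamma_\ell^+$ exactly when $H_\ell^{\pi_1(X')}\ne0$. ∎
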